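# Foresight Is Worth Only a Polylogarithmic Factor in Backlog: Stochastic Networks and Dynamic Matching with Post-allocation Service

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by the refugee matching model of Bansak et al. (2024), we study how much a planner who trades reward against congestion loses by not knowing the future. We prove that, in every stochastic network with i.i.d. inputs and bounded loads, any clairvoyant policy can be converted into an online one. The online policy earns the same reward up to negligible error, and each queue's average backlog grows from $B$ to at most $O(\log^2N)(B+1)$. Here $N$ is the largest of the horizon, the number of queues and the number of actions. The constant is absolute, and no slack, curvature or nondegeneracy is assumed. The conversion takes polynomial time, and a factor $\Omega(\log N)$ is necessary. The proof regresses the clairvoyant's actions on the input noise and reflects the anticipating part of the regression in time. For matching with quotas, tied cases and post-allocation service, we obtain a prior-free polynomial-time algorithm that is optimal on every instance, up to a factor $O(\log^2T)$ and additive terms.

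## 1. Introduction

Allocation decisions often create work. A refugee case placed at a local affiliate needs a case manager, and a patient admitted to a ward needs tests. A planner can shorten the resulting queues by diverting arrivals, but only by giving up reward. We ask how well this tradeoff can be managed online when there are many interacting queues.

### 1.1. Background on Matching with Post-allocation Service

Bansak et al. (2024) match $T$ arrivals to $m$ affiliates, each with a quota and a server, and charge $\gamma$ per unit of average backlog. Their prior-free algorithm has regret $O(\sqrt T+\gamma/\epsilon)$ when the servers have slack $\epsilon$, and $O(\sqrt{\gamma T})$ near critical load. They also show that linear regret is unavoidable when $\gamma=\Omega(T)$, and they suggest studying weaker benchmarks.

These bounds concern the worst instance and treat $m$ as a constant. On a given instance, the least achievable loss can be polynomially smaller. It depends on the reward distribution and on how the affiliates substitute for one another. This leads to our research question.

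> *Can an efficient online algorithm approach the best reward–backlog tradeoff of every instance, even one attained with hindsight, however many queues there are?*

### 1.2. Our Contributions

**A Prophet Inequality for Stochastic Networks (Section 3).** Theorem 1 answers the question for general networks. The online policy reproduces the clairvoyant's joint law of arrival types and actions, so it matches every bounded reward function at once. The backlog guarantee holds queue by queue. Applied to the hindsight linear program, the theorem gives a polynomial-time approximation algorithm for network control.

**A Prior-free, Instance-optimal Algorithm (Section 4).** In the model of Bansak et al., Theorem 2 gives an algorithm that knows neither the arrival distribution nor the service rates. Up to additive terms, it does as well as a clairvoyant whose congestion penalty is $O(\log^2T)$ times larger. This factor does not depend on the slack, the quotas or the share of tied cases. Proposition 1 shows that a logarithmic factor is needed in both theorems.

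### 1.3. Related Literature

The closest result is due to Spencer, Sudan and Xu (2014). For one queue with admission control, they show that the optimal online backlog diverges logarithmically in heavy traffic while the offline backlog stays bounded. Our lower bound adapts their example. Optimal reward–delay exponents are known under curvature conditions, for a fixed network (Berry and Gallager 2002, Neely 2007) or a single queue (Qu and Varma 2026).

Guarantees polylogarithmic in the number of queues are known for two-choice allocation on graphs, which has no rewards (Bansal and Feldheim 2022, Okechukwu 2026). Those results rest on graph decompositions. Goel and Hassibi (2023) compare causal and noncausal control with quadratic costs. We know of no earlier comparison for general networks whose factor is polylogarithmic in their size.

We borrow several tools:

- Linearization by projection goes back to Hájek (1968), and Pisier (1982) showed that it costs only a logarithm in normed spaces.
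- Our entropy estimate is a level-one inequality in the manner of Impagliazzo, Moore and Russell (2014).
- The policy has the disturbance-feedback form of Goulart, Kerrigan and Maciejowski (2006). Its rounding adapts the self-balancing walk of Alweiss, Liu and Sawhney (2021).
- Section 4 uses rollouts (Bertsekas, Tsitsiklis and Wu 1997) and the sensitivity of network flows (Granot and Veinott 1985).

## 2. Model and Preliminaries

**Notation.** We write $\|\cdot\|$ for the Euclidean norm and $\mathbf 1_i$ for the $i$th basis vector. The symbol $O(\cdot)$ hides absolute constants only.

**Stochastic Networks.** Our general model is in the style of Neely (2010). There are $m$ queues, $q$ actions and $T$ periods. In period $t$ a type $A_t\sim F$ arrives and the planner picks an action $a_t$. The action adds a load $v(A_t,a_t)\in\mathbb R^m$ with $\|v\|\le1$. A service vector $s_t\in[0,1]^m$, with independent coordinates and mean $r$, is then drawn. The types and the service vectors form two independent i.i.d. sequences. The backlog is
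$$b_t=(b_{t-1}+v(A_t,a_t)-s_t)_+,\qquad b_0=0 .$$
Loads may have either sign, so actions can admit, route or serve work. An unavailable action is modelled as a copy of an available one.

**Policies.** An *online* policy picks $a_t$ from $A_1,\dots,A_t$, $s_1,\dots,s_{t-1}$ and its own randomness. A *clairvoyant* policy sees all inputs and may split each period fractionally among the actions. The *average backlog* of a policy at queue $i$ is $B_i=\frac1T\sum_t\mathbb E b_{t,i}$. Its *type–action law* is the law of $(A_t,a_t)$ at a uniformly random $t$, with fractions read as probabilities.

**Matching with Post-allocation Service.** In the model of Bansak et al., a type consists of rewards $w\in[0,1]^m$ and possibly a target affiliate. A *tied* case must go to its target. A *free* case may go to any affiliate with unused quota, or stay unmatched. Affiliate $i$ has an integer quota $c_i=\rho_iT$ and service tokens $s_{t,i}\sim\mathrm{Ber}(r_i)$. With $z_{t,i}$ the match indicator, the objective is
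$$\mathsf{ALG}(\alpha,\gamma)=\sum_{t}w_t\cdot z_t-\alpha\sum_i\Big(\sum_tz_{t,i}-c_i\Big)_+-\frac\gamma T\sum_{t,i}b_{t,i}.$$
Let $n^\dagger_{t,i}$ count the cases tied to $i$ up to period $t$, and let $\nu_i$ be the probability of such a case. The benchmark $\mathsf{OPT}(\alpha,\gamma)$ maximizes the objective in hindsight, over fractional matchings that send at most $(c_i-n^\dagger_{T,i})_+$ free cases to each $i$. We assume $\nu_i\le\rho_i\le r_i$, which is weaker than their assumption, and $m,\alpha,\gamma\le T$ with $T\ge2$.

**Parameters.** Let $N=\max\{2,m,q,T\}$. For a large absolute constant $C_0$, set
$$H=C_0\ln N,\qquad \delta=e^{-H/3},\qquad\eta=1/20,\qquad M=\lceil 66H/\eta\rceil^2 .$$
A quantity is *negligible* if it is at most $N^{O(1)}\delta$, with an exponent that does not depend on $C_0$. We take $C_0$ so large that all such quantities are below $N^{-10}$. An event holds *w.h.p.* if it fails with negligible probability.

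## 3. Algorithm Design for the Known-Distribution Setting

### 3.1. Motivation: Linear Response of a Clairvoyant Policy

Run a clairvoyant policy on an independent copy of the inputs. We mark this copy by stars and extend it i.i.d. to all $t\in\mathbb Z$. Let $z^*_t(a)$ be the policy's fractions and $v^*_t=\sum_az^*_t(a)v(A^*_t,a)$. We use only the balance equation
$$b^*_t-b^*_{t-1}=v^*_t-s^*_t+\iota^*_t,\qquad b^*_0=0,\qquad b^*_t,\iota^*_t\in[0,2N]^m,\tag{1}$$
where $\iota^*_t$ is wasted service.

Let $U$ be an independent random period with $\mathbb P(U=t)=\tau_t$, where $\tau_1\ge\dots\ge\tau_T>\tau_{T+1}=0$. Define the policy's mean rule, the mean load and the drift:
$$x(A,a)=\mathbb E[z^*_U(a)\mid A^*_U=A],\qquad \bar v(A)=\sum_ax(A,a)v(A,a),\qquad\mu=\mathbb E\bar v(A_1)-r .$$
Following $x$ online earns the right reward, but it lets the *noise* $\xi_t=\bar v(A_t)-s_t-\mu$ accumulate. Let $V$ be the covariance matrix of $\xi_t$, so that $\|V\|\le2$. The clairvoyant cancels the noise by reacting to it. For a starred random variable $f$, we measure this reaction by
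$$\mathsf{cov}_k(f)=\mathbb E[f\,\xi^*_{U-k}]\in\mathbb R^m,\qquad k\in\mathbb Z .$$

Negative lags are reactions to the future. Our main idea is to replay lag $-k$ at lag $k$. We also slow the reaction by the factor $M$, which keeps it small enough to be added to a probability.

Formally, split the online horizon into *frames* of $M$ periods, and let $\Xi_u$ be the sum of $\xi_t$ over frame $u$. Put $y_u=0$ for $u\le0$ and $y_u=(I-V/H)y_{u-1}+\Xi_u$ for $u\ge1$.

**Definition 1 (Folded Response).** For $t$ in frame $u$,
$$R_t(f)=\frac1{MH}\sum_{k\in\mathbb Z}\mathsf{cov}_k(f)\cdot y_{u-1-|k|}.$$
The conditional response $R_t(f\mid A)$ is defined in the same way from $\mathrm{Cov}(f,\xi^*_{U-k}\mid A^*_U=A)$.

The response is linear in $f$, has mean zero, and depends only on online inputs before period $t$. It vanishes when $f$ is a function of $U$. We apply it to vectors coordinatewise. For a starred process $g$ with $g_0=0$, write
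$$\nabla g=\frac{\tau_{U+1}}{\tau_U}\,g_U-g_{U-1},\qquad\text{so that }\mathbb E\nabla g=0 .$$

**Lemma 1 (Response Bounds).** *Let $|f|,|g_t|\le1/\delta$. For fixed $t$, $A$ and $i$, each bound below holds with probability at least $1-8\delta^3$. In (b) and (c), $t$ is a multiple of $M$.*

*(a) $|R_t(f)|\le\eta(\mathbb E|f|+2\delta)$, and $|R_t(f\mid A)|\le\eta(\mathbb E[|f|\mid A^*_U=A]+2\delta)$.*

*(b) $\big|\sum_{t'\le t}R_{t'}(\nabla g)\big|\le O(H^2)(\mathbb E|g_U|+\delta)$.*

*(c) $\big|\sum_{t'\le t}(\xi_{t',i}-R_{t'}(\xi^*_{U,i}))\big|\le O(H^2)$.*

We prove the lemma in Appendix A.1. None of the bounds involves the dimension except through $H$.

### 3.2. Algorithm and Analysis

**Algorithm 1 (Folded-Response Policy).** The input is a base rule $x^\circ(A,\cdot)$ and perturbations $p_t(A,a)$ that depend only on inputs before period $t$. Let $\tilde v(A,a)=v(A,a)-\sum_{a'}x^\circ(A,a')v(A,a')$, $\kappa=4096H$ and $e_0=0$. In period $t$:

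1. Compute $P_t(A_t,a)=x^\circ(A_t,a)\big(1-\tilde v(A_t,a)\cdot e_{t-1}/\kappa\big)+p_t(A_t,a)$ for every $a$.
2. If $0\le P_t(A_t,\cdot)\le2x^\circ(A_t,\cdot)$, draw $a_t$ from $P_t(A_t,\cdot)$. Otherwise draw it from $x^\circ(A_t,\cdot)$.
3. Update $e_t=e_{t-1}+v(A_t,a_t)-\bar v(A_t)-\pi_t$, where $\pi_t=\int\sum_a(x^\circ-x+p_t)(A,a)\,v(A,a)\,dF(A)$.

The vector $e_t$ is the accumulated rounding error. By definition,
$$v(A_t,a_t)-s_t=\xi_t+\mu+\pi_t+e_t-e_{t-1}.\tag{2}$$

**Lemma 2 (Rounding).** *Suppose that $x^\circ\ge\max\{x/2,\delta\}$, $\sum_ap_t(A,a)=0$, $\mathbb Ep_t=0$ and $|p_t|\le N^{O(1)}/\delta$. Suppose also that, for each $(t,A,a)$, the bound $|p_t(A,a)|\le x^\circ(A,a)/2$ fails with probability at most $N^{O(1)}\delta^3$. Then w.h.p. $\|e_t\|_\infty=O(H)$ for all $t$. Moreover, each $(A_t,a_t)$ is within negligible total variation distance of the law $dF(A)\,x^\circ(A,a)$.*

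The proof is in Appendix A.2. We can now state our main result.

**Theorem 1 (Prophet Inequality for Stochastic Networks).** *For every network and every clairvoyant policy, with average backlogs $B^*_i$, there is an online policy such that:*

*(a) the two type–action laws are within total variation distance $N^{-10}$;*

*(b) $B_i\le\Lambda(B^*_i+1)$ for every queue $i$, where $\Lambda=O(\log^2N)$.*

*The online policy runs in time polynomial in $N$, given a sampler for the inputs and oracle access to the clairvoyant policy.*

For example, take rewards $w(A,a)\in[0,1]$ and holding costs $\theta_i\ge0$ per period. Let the clairvoyant solve the hindsight linear program with holding costs $\Lambda\theta_i$. Under the true costs, the online policy then earns at least the expected value of that program minus $\Lambda T\sum_i\theta_i+1$.

### 3.3. Proof of Theorem 1

**Step 1: Transferring the Balance Equation.** This step holds for any $\tau$. Let $\ell=(1-\tau_{U+1}/\tau_U)b^*_U\ge0$. At $t=U$, equation (1) reads
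$$\nabla b^*=\xi^*_U+\mu+\big(v^*_U-\bar v(A^*_U)\big)+\iota^*_U-\ell .$$
Taking expectations gives
$$\mu+\mathbb E\iota^*_U=\mathbb E\ell.\tag{3}$$

Put $p^*_t(A,a)=R_t(z^*_U(a)\mid A)$ and $\pi^*_t=\int\sum_ap^*_t(A,a)v(A,a)\,dF(A)$. Conditioning on $A^*_U$ shows that $\pi^*_t=R_t(v^*_U-\bar v(A^*_U))$. Applying $R_t$ to the balance equation therefore gives
$$\xi_t+\pi^*_t+R_t(\iota^*_U)=W_t-W_{t-1}+R_t(\ell),\qquad W_t:=\sum_{t'\le t}\big[\xi_{t'}-R_{t'}(\xi^*_U)+R_{t'}(\nabla b^*)\big].\tag{4}$$
By Lemma 1(b,c), w.h.p. $|W_{t,i}|\le O(H^2)(\mathbb Eb^*_{U,i}+1)$ for all $i$ and all multiples $t$ of $M$.

**Step 2: Bounding the Peak Backlog.** Take $\tau$ uniform. Run Algorithm 1 with $x^\circ=(1-q\delta)x+\delta$ and $p_t=p^*_t$. Lemma 1(a) gives $|p^*_t|\le\eta(x+2\delta)\le4\eta x^\circ$, so Lemma 2 applies. In particular, the type–action laws agree up to a negligible error.

Since $\|\pi_t-\pi^*_t\|\le2q\delta$, equations (2)–(4) give
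$$v(A_t,a_t)-s_t=(W_t+e_t)-(W_{t-1}+e_{t-1})-\big[\mathbb E\iota^*_U+R_t(\iota^*_U)\big]+\big[\mathbb E\ell+R_t(\ell)\big]+O(q\delta).$$
By Lemma 1(a), w.h.p. the first bracket is at least $-\delta$ and the second is at most $2\mathbb E\ell+\delta$, in every coordinate and period. Here $\mathbb E\ell=\mathbb Eb^*_T/T$.

Now sum over an interval of periods. Rounding its endpoints to multiples of $M$ costs at most $2M=O(H^2)$. So w.h.p. every interval sum of the net input to queue $i$ is at most
$$K_i=O(H^2)(B^*_i+1)+2\mathbb Eb^*_{T,i}.\tag{5}$$
The backlog $b_{t,i}$ is the largest such sum over intervals ending at $t$, so it is at most $K_i$.

**Step 3: Putting Everything Together.** It remains to remove the terminal term in (5). Step 2 applies to any window of consecutive periods, with $N$ unchanged. Inputs outside the window count as the clairvoyant's own randomness, and its initial backlog is added to the first $\iota^*$.

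Assume $T\ge4$, since otherwise the rule $x$ suffices. Choose $J$ with $4^{J+1}\le T<4^{J+2}$. For $0\le j\le J$, draw an integer $d_j$ uniformly from $[4^j,2\cdot4^j)$, and put $d_{J+1}=T$. Run the policy of Step 2 afresh on each window $(T-d_{j+1},T-d_j]$. In the one remaining period $T$, use the clairvoyant's mean rule for that period. This gives (a).

Let $K^{(j)}_i$ be the bound (5) for window $j$. The backlog is at most one plus the sum of $K_i^{(j)}$ over the windows already started. Hence, w.h.p.,
$$\sum_tb_{t,i}\le T+\sum_jd_{j+1}K^{(j)}_i .$$
Window $j$ has length at least $2\cdot4^j$, and $d_{j+1}\le16\cdot4^j$. So $d_{j+1}$ times the clairvoyant's average backlog in the window is at most $8\sum_t\mathbb Eb^*_{t,i}$, summed over the window. Averaged over $d_j$, the product of $d_{j+1}$ and the terminal backlog is at most $16\sum_{4^j\le d<2\cdot4^j}\mathbb Eb^*_{T-d,i}$. Summing over $j$ and using $\sum_jd_{j+1}=O(T)$ gives (b). Appendix A.3 bounds the running time. ∎

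## 4. Algorithm Design for the Prior-Free Setting

### 4.1. Motivation: Surrogate Flow Problem

Theorem 1 needs the distribution, and it respects quotas only in expectation. We remove both limitations for the matching model, where $q=m+1$ and $H=O(\log T)$.

We first let every case take any *label* $j\in\{0,\dots,m\}$, with load $\mathbf 1_j$ (where $\mathbf 1_0=0$) and gain $\tilde w_j$. For a free case, $\tilde w_j=w_j$ and $\tilde w_0=0$. For a case tied to $i$, $\tilde w_i=w_i$ and $\tilde w_j=w_i-2$ for $j\ne i$. Fix a penalty $\gamma'\ge0$.

**Definition 2 (Surrogate Flow Problem).** Each case $t$ supplies one unit of flow. It sends the unit to the sink with gain $\tilde w_{t,0}$, or to a node $(t,i)$ with gain $\tilde w_{t,i}$. The remaining arcs are:

- $(t,i)\to(t+1,i)$, which carries the backlog $b^*_{t,i}$ at cost $\gamma'/T$ per unit;
- $(t,i)\to(T+1,i)$, a service arc with capacity $s_{t,i}$, whose unused capacity is $\iota^*_{t,i}$;
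- $(T+1,i)\to\text{sink}$, with capacity $c_i$.

Let $\mathsf{FLOW}$ be the optimal value. Ties are broken lexicographically in a fixed order of the arcs.

The optimal flow is unique and integral, and it satisfies (1). For an estimated model $(\hat F,\hat r)$, define the *model error*
$$\omega=\sup_{\beta\in\mathbb R^{m+1}}\Big|\int\max_j(\tilde w_j+\beta_j)\,d(F-\hat F)\Big|+\sum_i|r_i-\hat r_i| .$$

**Lemma 3 (Stability of the Flow).** *Let $D=3\sqrt{mT}$.*

*(a) In any model, $b^*_{t,i}$ and $\sum_{t'\le t}\iota^*_{t',i}$ have standard deviation at most $D$.*

*(b) The expectations of $\mathsf{FLOW}$ under $(F,r)$ and $(\hat F,\hat r)$ differ by at most $2T\omega$.*

*(c) Let $\hat F$ be the empirical law of $n\le T$ periods, and let $\hat r_i$ be the larger of $\rho_i$ and the empirical service rate. Then $\mathbb E\omega=O(m\sqrt{H/n})$.*

Our algorithm plays the following game in each epoch.

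**Definition 3 (Labelling Game).** The game has $n\le T$ periods and integer caps $K_i$. In each period the player labels the case and collects its gain. It then sees the $m$ tokens one at a time and labels each with 0 or 1, paying 1 when the label differs from the token.

The labels drive a virtual backlog $\tilde b$ that starts at zero. At the end of each period, $\tilde b_i$ is truncated to $K_i$, and each unit removed is an *overflow*. With $\tilde Z_{t,i}$ the number of cases labelled $i$ up to period $t$, the final charge is
$$\sum_i\Big[\#\text{overflows at }i+\tilde b_{n,i}+\max_{t\le n}(\tilde Z_{t,i}-\rho_it)_+\Big].$$
The *score* is the total gain minus all payments and the final charge.

**Lemma 4 (Base Policy).** *Let $(\hat F,\hat r)$ be an empirical model as in Lemma 3(c). Let $\hat G$ and $\hat B_i$ be the expected total gain and the average backlogs of the optimal flow in that model. There are caps with $K_i+1\le C_1H^2(\hat B_i+1)$, for an absolute constant $C_1$, and an online policy whose expected score in that model is at least $n\hat G/T-O(mH^2D)$. Both are computable w.h.p. in polynomial time.*

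**Lemma 5 (Robust Rollout).** *Given such a policy, there is a polynomial-time online policy whose expected score under the true model is smaller by at most $n\omega+O(1)$.*

### 4.2. Algorithm and Analysis

**Algorithm 2 (Prior-Free Folded Response).** Set $\gamma'=3C_1H^2\gamma$ and $\Delta=\sqrt{TH}$. Tied cases always go to their targets, and a free case in period 1 stays unmatched. Epoch $k\ge0$ consists of the $n_k$ periods with $2^k<t\le\min\{2^{k+1},T\}$. In epoch $k$:

1. Form the empirical model of the first $2^k$ periods, and compute the caps $K^{(k)}$ and the policy of Lemma 4.
2. Play the labelling game on the real inputs, using the policy of Lemma 5.
3. Match a free case with label $i\ge1$ to affiliate $i$ if both tests below pass. Leave all other free cases unmatched.
   - *Backlog test:* $b_{t-1,i}\le K^{(k)}_i$.
   - *Quota test:* after this match, $i$ will have received at most $\rho_it-3\Delta$ cases.

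The algorithm uses only $T$, $\gamma$, the quotas and the observed history.

**Theorem 2 (Prior-Free Guarantee).** *Algorithm 2 runs in polynomial time. For some $\Lambda=O(\log^2T)$, on every instance,*
$$\mathbb E\,\mathsf{ALG}(\alpha,\gamma)\ \ge\ \mathbb E\,\mathsf{OPT}(\alpha,\Lambda\gamma)-\Lambda\gamma m-O\big(m^{3/2}\sqrt T\log^3T\big).$$

Define the *loss* of a policy as $\mathbb E\,\mathsf{OPT}(\alpha,0)$ minus its expected objective. This is the stronger notion of regret that Bansak et al. also bound. Let $\mathsf{Loss}^*=\mathbb E[\mathsf{OPT}(\alpha,0)-\mathsf{OPT}(\alpha,\gamma)]$. When $\alpha\ge1$, no policy has a smaller loss, because dropping free cases above a quota never hurts. Since $\mathsf{OPT}$ is convex in $\gamma$, Theorem 2 yields the following.

**Corollary 1 (Instance Optimality).** *On every instance, the loss of Algorithm 2 is at most $\Lambda(\mathsf{Loss}^*+\gamma m)+O(m^{3/2}\sqrt T\log^3T)$.*

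**Example 1.** Take one affiliate, uniform rewards, no tied cases, $\rho=r=1/2$ and $\gamma\ge1$. Accept rewards above $1/2-\epsilon$ while the backlog is below $\epsilon^{-1}\ln T$, and above $1/2+\epsilon$ otherwise. The standard birth–death computation for such two-rate rules bounds the loss by $O(T\epsilon^2+\gamma\epsilon^{-1}\ln T+\sqrt T)$. Optimizing $\epsilon$ shows that Algorithm 2 loses $\gamma^{2/3}T^{1/3}+\sqrt T$ up to logarithms. The earlier guarantee is $O(\sqrt{\gamma T})$.

An additive term of order $\gamma$ is unavoidable, by the impossibility instance of Bansak et al. The multiplicative factor is also needed, as we show in Appendix C.

**Proposition 1 (Lower Bound).** *Theorems 1 and 2 both fail for $\Lambda=o(\log T)$. This holds for $m=1$ and a known distribution, even if the additive terms are multiplied by any fixed power of $\log T$.*

### 4.3. Proof of Theorem 2

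Let $b^\dagger$ be the backlog that the tied cases alone would create, and put $K^{(-1)}=0$. The next lemma converts scores into real performance. Lemmas 3–6 are proved in Appendix B.

**Lemma 6 (From Labels to Matches).** *W.h.p., Algorithm 2 satisfies the following.*

*(a) Its total reward is at least the sum of its epoch scores minus $O(m\Delta)$.*

*(b) Its over-allocation at $i$ is $(n^\dagger_{T,i}-c_i)_+$, the same as the benchmark's.*

*(c) In epoch $k$, $b_{t,i}\le b^\dagger_{t,i}+1+\max\{K^{(k)}_i,K^{(k-1)}_i\}$.*

Let $B^\dagger=\frac1T\sum_{t,i}b^\dagger_{t,i}$ and $O^\dagger=\sum_i(n^\dagger_{T,i}-c_i)_+$. Since $n_{k+1}\le2n_k$, Lemma 6(c) bounds the congestion cost by
$$\gamma B^\dagger+3\gamma\sum_k\frac{n_k}T\sum_i(K^{(k)}_i+1)\ \le\ \gamma B^\dagger+\gamma'm+\sum_k\frac{n_k}T\,\gamma'\sum_i\hat B^{(k)}_i .$$

The quantity $\hat G^{(k)}-\gamma'\sum_i\hat B^{(k)}_i$ is the expectation of $\mathsf{FLOW}$ in the $k$th empirical model. By Lemma 3(b), it is at least $\mathbb E\,\mathsf{FLOW}-2T\omega_k$. By Lemma 3(c), $\sum_kn_k\mathbb E\omega_k=O(m\sqrt{HT})$. There are $O(\log T)$ epochs, and negligible events contribute $O(1)$. Lemmas 4–6 thus give
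$$\mathbb E\,\mathsf{ALG}\ge\mathbb E[\mathsf{FLOW}-\gamma B^\dagger-\alpha O^\dagger]-\gamma'm-O(mH^2D\log T).$$

Now take the benchmark solution for the penalty $\gamma+\gamma'$, and give label 0 to its $O^\dagger$ excess tied cases. This is a feasible flow. The benchmark's total average backlog is at least $B^\dagger$, so
$$\mathsf{FLOW}-\gamma B^\dagger-\alpha O^\dagger\ge\mathsf{OPT}(\alpha,\gamma+\gamma')-2O^\dagger .$$
Finally, $\mathbb EO^\dagger\le m\sqrt T$ because $\nu_i\le\rho_i$. The theorem follows with $\Lambda=1+3C_1H^2$. ∎

## 5. Conclusion and Future Directions

With i.i.d. inputs, knowing the future shrinks backlogs by at most a polylogarithmic factor and an additive polylogarithmic term, whatever the network. For dynamic matching, this comparison can be achieved efficiently and without a prior.

Three limitations remain. We do not close the gap between $\log N$ and $\log^2N$. Our running times are polynomials of large degree, so the algorithm of Bansak et al. remains the practical choice, and its worst-case bounds carry no logarithms. Finally, Theorem 2 is informative only when $\gamma m\log^2T$ and $m^{3/2}\sqrt T\log^3T$ are small compared with $T$.

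## Appendix A. Missing Proofs of Section 3

### A.1. Proof of Lemma 1

For $\|\theta\|\le1/2$, the variable $\theta\cdot\xi_t$ is a sum of independent centered terms of absolute value at most 1. Since $e^y\le1+y+y^2$ for $|y|\le1$,
$$\mathbb E\exp(\theta\cdot\xi_t)\le\exp(\theta^\top V\theta).\tag{6}$$
The same bound holds with $r-s_t$ in place of $\xi_t$. A Chernoff bound with parameter $1/\sqrt M\le1/8$ then shows, for deterministic vectors $\theta_l$, that
$$\max_l\|\theta_l\|\le4,\ \ \sum_l\theta_l^\top V\theta_l\le32H\quad\Longrightarrow\quad\mathbb P\Big(\Big|\sum_l\theta_l\cdot\Xi_l\Big|>33H\sqrt M\Big)\le2\delta^3.\tag{7}$$

**Claim 1.** *Let $0\le f\le e^H$ with $\mathbb Ef=1$, and let $k_0,k_1,\dots$ be distinct integers. Then $Z=\frac1H\sum_{j\ge0}\mathsf{cov}_{k_j}(f)\cdot y_{u-1-j}$ satisfies $\mathbb P(|Z|>33H\sqrt M)\le2\delta^3$.*

*Proof.* Let $\Gamma=V/H$, so that $0\preceq\Gamma\preceq I$. Expanding the recursion for $y$ gives $Z=\sum_{j=0}^{u-2}\theta_j\cdot\Xi_{u-1-j}$, where
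$$\theta_j=(I-\Gamma)\theta_{j-1}+\mathsf{cov}_{k_j}(f)/H,\qquad\theta_{-1}=0 .$$
Put $Q_J=\sum_{j\le J}\theta_j^\top V\theta_j$ and $S_J=\sum_{j\le J}\theta_j\cdot\mathsf{cov}_{k_j}(f)$. We bound $S_J$ from both sides.

For the lower bound, use $2\theta_j^\top(I-\Gamma)\theta_{j-1}\le\theta_j^\top(I-\Gamma)\theta_j+\|\theta_{j-1}\|^2$. This gives
$$\theta_j\cdot\mathsf{cov}_{k_j}(f)/H\ge\tfrac12\big(\|\theta_j\|^2-\|\theta_{j-1}\|^2+\theta_j^\top\Gamma\theta_j\big).$$
Summing over $j$ yields $S_J\ge\frac H2\|\theta_J\|^2+\frac12Q_J$.

For the upper bound, let $\bar\theta=\max_{j\le u-2}\|\theta_j\|$ and $\lambda=1/\max\{4,2\bar\theta\}$. We apply the Gibbs inequality $\mathbb E[fX]\le\mathbb E[f\ln f]+\ln\mathbb Ee^X$ to $X=\lambda\sum_{j\le J}\theta_j\cdot\xi^*_{U-k_j}$. The terms of $X$ are independent, so (6) gives $\lambda S_J\le H+\lambda^2Q_J$. As $\lambda\le1/4$, the two bounds imply
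$$\tfrac H2\|\theta_J\|^2+\tfrac14Q_J\le H\max\{4,2\bar\theta\}.$$
Choosing $J$ to attain $\bar\theta$ gives $\bar\theta\le4$. Then $Q_J\le32H$ for every $J$, and (7) applies. ∎

For a general $f$ with $|f|\le1/\delta$, write $f=(f_++\delta)-(f_-+\delta)$. Each part, divided by its mean, is at most $\delta^{-3}=e^H$. Hence $|Z|\le33H\sqrt M(\mathbb E|f|+2\delta)$ with probability at least $1-4\delta^3$. The same proof works conditionally on $A^*_U=A$, with $\xi^*_U$ replaced by $r-s^*_U$.

*Part (a).* The quantity $MR_t(f)$ is the sum of two such variables $Z$, one for the lags $k\ge0$ and one for the lags $k<0$. The bound follows from $66H/\sqrt M\le\eta$.

*Part (b).* Let $g^+=(\tau_{U+1}/\tau_U)g_U$, so that $|g^+|\le|g_U|$. Shifting the time index gives
$$\mathsf{cov}_k(g_{U-1})=\sum_t\tau_{t+1}\mathbb E[g_t\xi^*_{t-(k-1)}]=\mathsf{cov}_{k-1}(g^+).$$
So $\mathsf{cov}_k(\nabla g)=\mathsf{cov}_k(g^+)-\mathsf{cov}_{k-1}(g^+)$. For $t=uM$, the coefficient of $y_{u-1-j}$ in $\sum_{t'\le t}R_{t'}(\nabla g)$ collects the lags $|k|\le j$, and these telescope:
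$$\sum_{t'\le t}R_{t'}(\nabla g)=\frac1H\sum_{j\ge0}\big(\mathsf{cov}_j(g^+)-\mathsf{cov}_{-j-1}(g^+)\big)\cdot y_{u-1-j}.$$
This is a difference of two variables $Z$, and $H\sqrt M=O(H^2)$.

*Part (c).* In frame $u$, $MR_t(\xi^*_U)=\Gamma y_{u-1}=y_{u-1}-y_u+\Xi_u$. The sum in (c) therefore equals $y_{u,i}=\sum_j\big((I-\Gamma)^j\mathbf 1_i\big)\cdot\Xi_{u-j}$. These coefficients satisfy the hypothesis of (7), because $\sum_j\Gamma(I-\Gamma)^{2j}\preceq I$. ∎

### A.2. Proof of Lemma 2

Let $L=\int\sum_ax^\circ\tilde v\tilde v^\top dF$, so that $0\preceq L\preceq I$. The numbers $P_t(A,\cdot)$ sum to one. If they were used for every type, the conditional mean of $e_t-e_{t-1}$ given the past would be $-Le_{t-1}/\kappa$. Hence
$$e_t=(I-L/\kappa)e_{t-1}+\zeta_t+\mathrm{err}_t .$$
Here $\zeta_t$ is $v(A_t,a_t)-\bar v(A_t)$ minus its conditional mean, and $\|\zeta_t\|\le4$. Both $e_t$ and $P_t$ are always bounded by $N^{O(1)}/\delta$. So $\|\mathrm{err}_t\|$ is at most $N^{O(1)}/\delta$ times the $F$-measure of the types that would fall back to $x^\circ$.

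The probabilities actually used never exceed $2x^\circ$. Also $|x-x^\circ|\le x^\circ$, which gives $(\theta\cdot\sum_ax\tilde v)^2\le\sum_ax^\circ(\theta\cdot\tilde v)^2$. Since $v-\bar v=\tilde v-\sum_ax\tilde v$, the conditional variance of $\theta\cdot\zeta_t$ is at most $4\theta^\top L\theta$.

Define $\hat e_t=(I-L/\kappa)\hat e_{t-1}+\zeta_t$ with $\hat e_0=0$. Fix $\theta$ with $\|\theta\|\le2$. Then $\theta\cdot\hat e_t$ is a sum of martingale differences bounded by 8. Their total conditional variance is at most $16\kappa$, because $\sum_jL(I-L/\kappa)^{2j}\preceq\kappa I$. A Chernoff bound with parameter $1/256$ gives
$$\mathbb P(|\theta\cdot\hat e_t|>\kappa/8)\le2\exp(\kappa/4096-\kappa/2048)=2\delta^3.\tag{8}$$

Call a type $A$ *bad* at time $t$ if, for some $a$, either $|p_t(A,a)|>x^\circ(A,a)/2$ or $|\tilde v(A,a)\cdot\hat e_{t-1}|>\kappa/8$. Let $\varepsilon$ be the sum over $t$ of the $F$-measure of the bad types. By (8) and Fubini's theorem, $\mathbb E\varepsilon\le N^{O(1)}\delta^3$.

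If $\|e_{t-1}-\hat e_{t-1}\|\le1$, every type that is not bad has $x^\circ/4\le P_t\le7x^\circ/4$ and does not fall back. By induction on $t$, $\|e_t-\hat e_t\|\le N^{O(1)}\varepsilon/\delta$ for all $t$, provided this bound is at most 1. By Markov's inequality, the proviso fails with probability at most $N^{O(1)}\delta^2$. Together with (8) for $\theta=\mathbf 1_i$, this bounds $\|e_t\|_\infty$.

It also follows that $\mathbb E\|e_t-\hat e_t\|$ is negligible. Since $\mathbb E\hat e_t=0$ and $\mathbb Ep_t=0$, the difference $\mathbb EP_t-x^\circ$ is negligible. A fallback occurs with probability at most $N^{O(1)}\delta^2$ and changes $P_t$ by at most $N^{O(1)}/\delta$. This proves the claim about the law of $(A_t,a_t)$. ∎

### A.3. Running Time

Algorithm 1 uses $x(A_t,\cdot)$, the conditional covariances at $A_t$, $\mu$, $V$ and the coefficients of $\pi_t$, for lags $|k|\le T$. Each is the mean of a variable bounded by $N^{O(1)}$ that can be sampled with $O(1)$ clairvoyant runs. To condition on $A^*_U=A$, we plant $A$ in period $U$. Products of conditional means are sampled with independent runs. So polynomially many runs give accuracy $\delta^c$ w.h.p., for any fixed $c$.

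For a fixed history, $P_t(A_t,a)$ is a $\delta^{-O(1)}$-Lipschitz function of these means. By Appendix A.2, w.h.p. it lies in $[x^\circ/4,7x^\circ/4]$, and $x^\circ\ge\delta$. The estimated probabilities, once renormalized, therefore select the same branch and are negligibly close to the exact ones. The exact and estimated policies can thus be coupled to act identically w.h.p. ∎

## Appendix B. Missing Proofs of Section 4

### B.1. Proof of Lemma 3

*Part (a).* Change one token or one type. Decompose the difference of the two optimal flows into simple unit cycles that agree with it in sign on every arc. Suppose a cycle avoids the changed arc or case node. It could then be added to one optimum and subtracted from the other, which contradicts optimality and uniqueness. At most one cycle passes through the changed arc or node, so the difference is at most one simple cycle.

Hence $b^*_{t,i}$ changes by at most 1. The cycle uses at most two service arcs into $(T+1,i)$, so cumulative waste changes by at most 3. There are $(m+1)T$ independent inputs. The Efron–Stein inequality bounds both variances by $\frac92(m+1)T\le D^2$.

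*Part (b).* Replace the input distributions one input at a time. As a function of one type, $\mathsf{FLOW}$ has the form $\max_j(\tilde w_j+\beta_j)$. As a function of one token, it changes by at most 2, since the case that used the token can be relabelled 0. Summing over the inputs gives $2T\omega$.

*Part (c).* We may shift $\beta$ so that its maximum is 0. Since $\tilde w_j\in[-2,1]$, we may then raise every coordinate to at least $-3$. The integrand is bounded and 1-Lipschitz in $\beta$ for the maximum norm. Hoeffding's inequality on a grid of mesh $1/T$ bounds the expected supremum by $O(\sqrt{mH/n})$. Finally, $\mathbb E|r_i-\hat r_i|\le n^{-1/2}$, because $r_i\ge\rho_i$. ∎

### B.2. Proof of Lemma 4

We work in the empirical model and drop the hats. The optimal flow is the clairvoyant policy, and tokens are labelled truthfully.

**Step 1: Tapering the Horizon.** Take $\tau_t=\frac{2(T+1-t)}{T(T+1)}$. Then $\mathbb Eb^*_U\le2B$ and $\mathbb E\ell\le2B/T$, which removes the terminal term of (5).

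Let $x^{\rm unif}$ be the mean rule under uniform weights, and put $x^\circ=(1-q\delta)x^{\rm unif}+\delta$. Then $x\le\frac{2T}{T+1}x^{\rm unif}\le2x^\circ$. The rule $x^\circ$ gains $G/T$ per period, up to a negligible error.

Write $\bar z_i=\int x(A,i)\,dF$ and $z^\circ_i=\int x^\circ(A,i)\,dF$. The quota gives $z^\circ_i\le\rho_i+\delta\le r_i+\delta$. Hence
$$\sigma_i:=r_i-z^\circ_i+\mathbb E\ell_i+2\delta>0 .$$

**Step 2: Replacing Waste by Rerouting.** The rule $x^\circ$ may leave less spare service than the tapered solution wastes. We make up the difference by rerouting cases. Let $J_{ij}=\int x(A,i)x^\circ(A,j)\,dF$. Put $h_{t,0}=0$ and solve
$$(\mathbb E\iota^*_{U,i}+2\delta)\,h_{t,i}+\sum_{j=0}^mJ_{ij}(h_{t,i}-h_{t,j})=R_t(\iota^*_{U,i}),\qquad i=1,\dots,m.\tag{9}$$
This system is strictly diagonally dominant with margin $2\delta$. When the bounds of Lemma 1(a) hold, looking at the coordinate of largest absolute value gives $\|h_t\|_\infty\le\eta$. Since $\sum_jJ_{ij}=\bar z_i$, equation (3) turns (9) into
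$$(\sigma_i+z^\circ_i)h_{t,i}-\sum_jJ_{ij}h_{t,j}=R_t(\iota^*_{U,i}).\tag{10}$$

Run Algorithm 1 with
$$p_t(A,i)=p^*_t(A,i)+x^\circ(A,i)h_{t,i}-x(A,i)\sum_jx^\circ(A,j)h_{t,j},\qquad i=0,\dots,m .$$
These perturbations sum to zero and have mean zero. When the bounds of Lemma 1(a) hold, they are at most $7\eta x^\circ\le x^\circ/2$ in absolute value. So Lemma 2 applies.

By (10), $\pi_t=z^\circ-\bar z+\pi^*_t+R_t(\iota^*_U)-\sigma h_t$, with the product taken coordinatewise. Let $z_t$ be the load of the chosen label. Equations (2) and (4) give
$$z_t-s_t=z^\circ-r-\sigma h_t+R_t(\ell)+(W_t+e_t)-(W_{t-1}+e_{t-1}).\tag{11}$$

**Step 3: Bounding Overflows.** We have $z^\circ-r-\sigma h_t=-\sigma(1+h_t)+\mathbb E\ell+2\delta$, and w.h.p. this is at most $\mathbb E\ell+2\delta$. As in the derivation of (5), w.h.p. all interval sums of $z_{t,i}-s_{t,i}$ are $O(H^2)(B_i+1)$. We take $K_i$ of this order, using a sampled estimate of $B_i$. Then w.h.p. there are no overflows.

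**Step 4: Bounding the Remaining Charges.** Let $g$ be $b^*_i$ or the cumulative waste at $i$. Responses vanish on functions of $U$, so we may replace $g_t$ by $g_t-\mathbb Eg_t$. Then $\mathbb E|g_t|\le D$ by Lemma 3(a). The variable $g_U-g_{U-1}-\nabla g$ has expected absolute value at most $\tau_1D\le2D/T$. By Lemma 1(a,b), w.h.p., at all multiples $t$ of $M$,
$$\Big|\sum_{t'\le t}R_{t'}(g_U-g_{U-1})\Big|=O(H^2D).$$

The choice $g=b^*_i$, with Lemma 1(c), bounds $W_{t,i}+\sum_{t'\le t}R_{t'}(\ell_i)$ by $O(H^2D)$. The other choice bounds the partial sums of the right side of (10).

Let $\bar h_i$ be the maximum of $|\sum_{t'\le t}h_{t',i}|$ over multiples $t$ of $M$. Then (10) gives
$$(\sigma_i+z^\circ_i)\bar h_i\le O(H^2D)+\sum_jJ_{ij}\bar h_j .$$
Summing over $i$ and using $\sum_iJ_{ij}\le z^\circ_j$ yields $\sum_i\sigma_i\bar h_i=O(mH^2D)$.

By Hoeffding's inequality, the partial sums of $s_{t,i}-r_i$ are w.h.p. at most $\Delta$ in absolute value. Summing (11) now gives, w.h.p.,
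$$\sum_i\max_t|\tilde Z_{t,i}-z^\circ_it|=O(mH^2D).$$
Since $z^\circ_i\le\rho_i+\delta\le r_i+\delta$, this bounds the quota charge. It also bounds $\sum_i\tilde b_{n,i}$, as each $\tilde b_{n,i}$ is at most an interval sum of $z_{t,i}-s_{t,i}$. The expected score follows.

Appendix A.3 gives the running time, because the flow problem is polynomial and the solution of (9) is $\delta^{-O(1)}$-Lipschitz in its data. ∎

### B.3. Proof of Lemma 5

We maintain a virtual history $\mathcal H$, whose types lie in the support of $\hat F$ and whose labels are those actually played. The base policy reads token labels as tokens, so it is defined on every such history. Let $\mathcal V(\mathcal H)$ be its expected remaining score from $\mathcal H$ in the empirical model, including the final charge.

Before a case arrives, put $\beta_j=\max_{\hat A}\mathcal V(\mathcal H,\hat A,j)$, with the maximum over the support of $\hat F$. Give the real case the label $j$ that maximizes $\tilde w_j+\beta_j$. Append $j$ and the maximizing $\hat A$ to $\mathcal H$. The expected gain plus the new value of $\mathcal V$ is
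$$\int\max_j(\tilde w_j+\beta_j)\,dF .$$
Under $\hat F$, the same integral is at least $\mathcal V(\mathcal H)$, since the base policy's choice is one of those compared. The step thus loses at most the first term of $\omega$.

Token $i$ is labelled in the same greedy way. The maximum over its two labels changes by at most 1 with the token, so this step loses at most $|r_i-\hat r_i|$. Summing over all steps gives $n\omega$.

Scores are bounded by $N^{O(1)}$. Polynomially many simulations therefore estimate each required value of $\mathcal V$ within $T^{-3}$ w.h.p., at a total cost of $O(1)$. ∎

### B.4. Proof of Lemma 6

*Part (a).* Call a tied case *mislabelled* if its label is not its target, and a token mislabelled if its label differs from it. Track $(b_i-\tilde b_i)_+$ through arrivals, services, truncations and the resets between epochs.

This quantity rises by at most one in period 1, and by at most one for each mislabelled tied case, mislabelled token or overflow at $i$. It rises by at most $\tilde b_{n,i}$ at a reset, and it never rises otherwise. It falls by one whenever a free case fails the backlog test, since then $b_{t-1,i}>K_i\ge\tilde b_{t-1,i}$. So the number of these failures is at most the total of the rises.

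Next, let $t_0$ be the last period in which a case fails the quota test at $i$. By then $i$ has received more than $\rho_it_0-3\Delta-1$ cases. On the other hand, it has received at most one plus the number of labels $i$, plus the mislabelled cases tied to $i$, minus the failures. So the failures number at most the quota charges of all epochs, plus those mislabelled cases, plus $3\Delta+2$.

Each failure loses reward at most 1. The score charges 2 for each mislabelled tied case and 1 for each of the other items. This proves (a).

*Parts (b) and (c).* By Hoeffding's inequality, w.h.p. $|n^\dagger_{t,i}-\nu_it|\le\Delta/2$ and $|\sum_{t'\le t}s_{t',i}-r_it|\le\Delta/2$ for all $t$ and $i$. We work on this event.

If no free case is matched to $i$, part (b) is immediate. Otherwise let $t_0$ be the last period in which one is. Affiliate $i$ then receives at most $\rho_it_0-3\Delta+\nu_i(T-t_0)+\Delta\le c_i$ cases in total. This proves (b).

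For (c), let $X_t=b_{t,i}-b^\dagger_{t,i}\ge0$. It rises only when a free case is matched to $i$. In any other period, if it is positive and the tied-only queue wastes a token, it falls by one.

Let $t_0\le t$ be the last period in which a free case was matched to $i$. If there is none, then $X_t=0$. If $t_0>t/2$, then $t_0$ lies in epoch $k$ or $k-1$, and the backlog test gives (c).

Suppose instead that $t_0\le t/2$. The quota test bounds the number of free matches up to $t_0$, so
$$X_{t_0}\le(r_i-\nu_i)t_0-2\Delta .$$
The waste of the tied-only queue up to time $t'$ is the running maximum of tokens minus tied cases. It is therefore within $\Delta$ of $(r_i-\nu_i)t'$. So this queue wastes at least $(r_i-\nu_i)(t-t_0)-2\Delta\ge X_{t_0}$ tokens in $(t_0,t]$, and $X_t=0$. ∎

## Appendix C. Proof of Proposition 1

Let $T$ be large and even, with $m=1$, $\rho=r=1/2$, $\gamma=T^{3/4}$ and $\epsilon=T^{-1/32}$. All cases are free. The reward is 1 with probability $1/2+\epsilon$ and 0 otherwise.

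**Step 1: The Clairvoyant.** We use the no-job-left-behind rule of Spencer, Sudan and Xu (2014). Imagine admitting all cases of reward 1 and serving them last-in-first-out. Keep only those that are served by time $T$.

Let $S_t=\sum_{t'\le t}(w_{t'}-s_{t'})$, a walk with bounded steps and drift $\epsilon$. The backlog of the kept cases at time $t$ is at most $\max_{t'\ge t}(S_t-S_{t'})$. The number of wasted tokens is $\max_{t\ge0}(-S_t)$. Both have mean $O(1/\epsilon)$, and trimming to the quota costs $O(\sqrt T)$. So the clairvoyant earns $T/2-O(\sqrt T)$ with average backlog $O(1/\epsilon)$.

**Step 2: Online Policies.** We may assume that only cases of reward 1 are matched. Let $B$ be the average backlog and $I$ the expected number of wasted tokens. The expected reward is $T/2-I+\mathbb Eb_T$. Comparing $b_T$ with the last $\lceil\sqrt T\rceil$ backlogs gives $\mathbb Eb_T\le\sqrt T(B+2)$.

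Put $\phi(b)=e^{-8\epsilon b}$. Given the past, $z_t$ is independent of $s_t$ and has mean at most $1/2+\epsilon$. For small $\epsilon$,
$$\mathbb E[e^{-8\epsilon(z_t-s_t)}\mid\text{past}]\ge\big(\tfrac12-\epsilon+(\tfrac12+\epsilon)e^{-8\epsilon}\big)\frac{1+e^{8\epsilon}}2\ge1+6\epsilon^2 .$$
Reflection at zero lowers $\phi$ by $e^{8\epsilon}-1\le16\epsilon$ for each wasted token. Sum over $t$, and use $\phi(b_T)\le\phi(0)$ and Jensen's inequality. This gives
$$I\ge\tfrac38\,\epsilon T e^{-8\epsilon B}.$$
Hence either $B\ge\ln T/(64\epsilon)$ or $I\ge\frac38T^{27/32}$.

**Step 3: Putting Everything Together.** An online policy with reward $T/2-O(\sqrt T)$ must have $B=\Omega(\epsilon^{-1}\log T)$. Since $1/\epsilon$ exceeds every power of $\log T$, this proves the claim for Theorem 1.

For Theorem 2, note that $\gamma\epsilon^{-1}\log T=T^{25/32}\log T$. In both cases of Step 2, the online objective is therefore at most $T/2-\Omega(\gamma\epsilon^{-1}\log T)$. By Step 1,
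$$\mathbb E\,\mathsf{OPT}(\alpha,\Lambda\gamma)\ge T/2-O(\sqrt T+\Lambda\gamma/\epsilon).$$
This forces $\Lambda=\Omega(\log T)$. ∎
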